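\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=2.1cm,right=2.1cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\imag}{\operatorname{Im}}

\title[Huygens' principle on complete manifolds]{Huygens' principle and the wave extension problem on complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global form of Hadamard's conjecture in all dimensions: the wave equation of a complete Riemannian metric on $\R^n$, with a non-negative potential, satisfies Huygens' principle only if the metric is flat and the potential vanishes. Nothing is assumed about curvature or behaviour at infinity. The same conclusion holds as soon as the wave extension problem has a kernel with finitely many terms. The proof rests on a structure theorem, according to which all conjugate points then have even multiplicity. We also solve Hadamard's problem for arbitrary metrics and potentials on tori, on spheres, and on closed simply connected manifolds of dimension at most seven.
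\end{abstract}

\maketitle

\section{Introduction}

Since the work of Caffarelli and Silvestre \cite{CS}, fractional powers of operators have commonly been studied through local equations in one more variable. Kemppainen, Sj\"ogren and Torrea \cite{KST} found a hyperbolic version of this method. For a non-negative self-adjoint operator $L$ and $0<\sigma<1$, they realized $L^\sigma$ as a Dirichlet-to-Neumann map for the wave extension equation
\begin{equation}\label{ext}
  \partial_t^2u+\frac{1-2\sigma}{t}\,\partial_tu+Lu=0,\quad t>0.
\end{equation}
For the Laplacian on $\R^n$, $n\le5$, they computed the kernel of the Neumann problem from the Schr\"odinger kernel. It is built from a single power of $t^2-|x-y|^2$, and in limiting cases it collapses onto the sphere $|x-y|=t$, as in Huygens' principle.

We ask which other media have such kernels. Let $L=-\Delta+V$ on a Riemannian manifold $X$ of dimension $n$. The kernel of the Neumann problem for \eqref{ext} is, up to a constant, given by the formal series
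\begin{equation}\label{series}
  \sum_{k\ge0}4^{-k}\,U_k(x,y)\,\chi^{\sigma-\frac n2+k}\big(t^2-d(x,y)^2\big),
  \qquad \chi^a(\tau)=\frac{\tau_+^a}{\Gamma(a+1)}.
\end{equation}
Here $U_k$ are the Hadamard coefficients, which also appear in the short-time expansions of the Schr\"odinger and heat kernels. The wave equation $\partial_t^2u+Lu=0$ satisfies Huygens' principle precisely when $n$ is odd and the series stops before the index $k=\frac{n-1}{2}$. Our question therefore contains Hadamard's problem \cite{Had} for time-independent media.

The statement known as Hadamard's conjecture says that Huygens' principle holds only for the ordinary wave equation, up to trivial changes of variables. It is false in general; see \cite{Gun,BSW} for its history and for the detailed results available when $n=3$. For $n\ge5$, Stellmacher \cite{Ste} found counterexamples with singular potentials on flat space. These led to the Calogero--Moser potentials of Berest and Veselov \cite{BV} and to the locus configurations of Chalykh, Feigin and Veselov \cite{CFV}; see also \cite{Ili}. Curved examples include odd-dimensional spheres and hyperbolic spaces, and other symmetric spaces with even root multiplicities, each with a suitable constant potential \cite{LP,Hel,OS}. In higher dimensions, the converse results known to us concern either flat metrics or special families of spaces.

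Our main result says that the conjecture becomes true, in every dimension, when the medium is complete and topologically trivial:

\smallskip
\emph{Let $\R^n$ carry any complete Riemannian metric and let $V\ge0$. If $\partial_t^2u-\Delta u+Vu=0$ satisfies Huygens' principle, or merely if the series \eqref{series} terminates, then the metric is flat and $V=0$.}
\smallskip

\noindent This is Theorem \ref{main}, which applies to all aspherical manifolds. Huygens' principle is assumed only locally, and there are no conditions at infinity. None of the hypotheses on completeness, topology and the sign of $V$ can be dropped.

The proof has two parts. In Theorem \ref{even} we show, for any complete $X$ and any $V$, that if \eqref{series} terminates then \emph{every conjugate point has even multiplicity}. The last non-zero coefficient solves the elliptic equation $LU=0$, and this restricts the singularities it can have on a caustic. Morse theory then excludes conjugate points on aspherical manifolds. In their absence the series is exact on the universal cover, and the heat kernel is a Gaussian times a polynomial in time. Croke's isoperimetric inequality forces this polynomial to be constant, and the maximum principle gives flatness.

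Section \ref{secclosed} concerns closed manifolds, with no sign condition on $V$. On a torus, and on any closed aspherical manifold with amenable fundamental group, only flat metrics with $V=0$ occur (Theorem \ref{torus}). On a homotopy sphere, Huygens' principle singles out the round metric and the potential of Lax and Phillips (Theorem \ref{sphere}). There are no other closed simply connected examples when $n\le7$ (Corollary \ref{seven}).

Several ideas come from earlier work. Testing a terminating expansion at a singular hypersurface is the method of \cite{BV98,CFV} for singular potentials on flat space. Here the coefficients are smooth, and the hypersurface is the conjugate locus. Lemma \ref{fibres} is close in spirit to a theorem of Ozawa \cite{Oza}. Manifolds with perfect energy functionals, and their relation to the Blaschke conjecture, were studied by Terng and Thorbergsson \cite{TT} and by Wiesendorf \cite{Wie}. Proposition \ref{rigid} is a relative of the rigidity theorem of Carron and Tewodrose \cite{CT} for spaces with a Euclidean heat kernel.

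Throughout, $X$ is a smooth connected Riemannian manifold without boundary, $n\ge2$, and $V$ is smooth and real. We call $X$ aspherical if its universal cover $\widetilde X$ is contractible. Analytic means real analytic. The distributions $\chi^a$ are defined for all $a$ by analytic continuation, so that $\chi^{-1}=\delta$.

\section{A global form of Hadamard's conjecture}\label{secmain}

For $y\in X$ and $v\in T_yX$, write $r=|v|$ and let $\Theta$ be the Jacobian determinant of $\exp_y$ at $v$, computed in a parallel frame along the geodesic. For $x=\exp_yv$ near $y$, the Hadamard coefficients $U_k(x,y)$ are the unique smooth solutions of
\begin{equation}\label{transport}
  U_0=\Theta^{-1/2},\qquad (k+r\partial_r)\big(\Theta^{1/2}U_k\big)=-\Theta^{1/2}LU_{k-1},\quad k\ge1,
\end{equation}
where $L$ acts in $x$. We say that $L$ has a \emph{finite Hadamard expansion} if $U_{M+1}$ vanishes near the diagonal for some $M\ge0$. All later coefficients then vanish as well. This property is local, so it passes to $\widetilde X$.

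Huygens' principle is understood in Hadamard's local sense: near its pole, each forward fundamental solution of $\partial_t^2+L$ is supported on the light cone. The Hadamard coefficients of $\partial_t^2+L$ do not depend on time. Hadamard's criterion \cite{Had,Gun} therefore takes the following form: \emph{Huygens' principle holds if and only if $n$ is odd and $U_{(n-1)/2}$ vanishes near the diagonal.}

\begin{theorem}\label{main}
Let $X$ be complete and aspherical, and let $V\ge0$. If $L$ has a finite Hadamard expansion, then $X$ is flat and $V=0$.
\end{theorem}

\begin{cor}\label{cormain}
Let $X$ be complete and aspherical, and let $V\ge0$.
\begin{itemize}
\item The equation $\partial_t^2u+Lu=0$ satisfies Huygens' principle if and only if $n$ is odd, $X$ is flat and $V=0$.
\item Let $0<\sigma<1$. Equation \eqref{ext} has, near the diagonal and for small $t$, a solution
\begin{equation}\label{finite}
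  \sum_{k=0}^Mc_k(x,y)\,\chi^{\sigma-\frac n2+k}\big(t^2-d(x,y)^2\big)
\end{equation}
with smooth $c_k$ and $c_0(y,y)=1$ if and only if $X$ is flat and $V=0$.
\end{itemize}
\end{cor}

\begin{proof}[Proof of Corollary \ref{cormain}]
If $X$ is flat and $V=0$, then $U_1=0$. The first claim thus follows from Theorem \ref{main} and Hadamard's criterion.

For the second, let $a=\sigma-\frac n2+k$. The identities $\Delta r^2=2n+2r\partial_r\log\Theta$ and $\tau\chi^{a-2}(\tau)=(a-1)\chi^{a-1}(\tau)$ give, for smooth $c=c(x)$,
\begin{equation}\label{step}
  \Big(\partial_t^2+\frac{1-2\sigma}{t}\partial_t+L\Big)(c\,\chi^a)
  =4\Theta^{-1/2}(k+r\partial_r)(\Theta^{1/2}c)\,\chi^{a-1}+(Lc)\,\chi^a ,
\end{equation}
with $\chi^a$ and $\chi^{a-1}$ evaluated at $t^2-r^2$. For fixed $r>0$, the distributions $\chi^{a+i}(t^2-r^2)$, $i\in\Z$, are linearly independent near $t=r$. Hence \eqref{finite} solves \eqref{ext} exactly when $c_k=4^{-k}U_k$ and $U_{M+1}=0$, and Theorem \ref{main} applies.
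\end{proof}

We now prepare the proof of Theorem \ref{main}. The first lemma allows us to pass from small distances to large ones.

\begin{lemma}\label{analytic}
If $L$ has a finite Hadamard expansion, then the metric and $V$ are analytic in harmonic coordinates.
\end{lemma}

\begin{proof}
The term of degree $i$ in the Taylor series of $v\mapsto U_k(\exp_yv,y)$ is a universal polynomial in $v$ and in the covariant derivatives at $y$ of $V$ and of the curvature tensor. It has weight $2k+i$, if derivatives of order $l\ge0$ of these two quantities are given weight $l+2$. Write $\approx$ for equality modulo terms that are at least quadratic in such derivatives. Let $\Delta_v$ be the Euclidean Laplacian in $v$, let $S$ be the scalar curvature, and put $R_i=(\nabla_v^i\Ric)(v,v)$ and $S_i=\nabla_v^iS$.

The Jacobi equation gives
\[
  U_0\approx1+\sum_{i\ge0}\frac{i+1}{2(i+3)!}\,R_i .
\]
By \eqref{transport}, $(1+r\partial_r)U_1\approx\Delta_vU_0-V$, and $(k+r\partial_r)U_k\approx\Delta_vU_{k-1}$ for $k\ge2$. So each homogeneous term of $U_k$ agrees, in the sense of $\approx$, with a positive multiple of the corresponding term of $\Delta_v^kU_0-\Delta_v^{k-1}V$. The contracted Bianchi identity yields
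\[
  \Delta_vR_i\approx i(i-1)\Delta R_{i-2}+(2i+2)S_i,\qquad \Delta_vS_i\approx i(i-1)\Delta S_{i-2},
\]
where $\Delta$ on the right acts on $\Ric$ and $S$. By induction, $\Delta_v^kR_{2k-2}\approx2k^2(2k-2)!\,\Delta^{k-1}S$. Also, $\Delta_v^kR_{2k}$ is $(2k)!\,(\Delta^k\Ric)(v,v)$ plus a multiple of $\nabla_v^2\Delta^{k-1}S$, in the same sense. For $k>M$, the vanishing of the terms of degree $0$ and $2$ in $U_k$ therefore gives
\begin{equation}\label{leading}
  \Delta^{k-1}\Big(\frac{k}{4k+2}\,S-V\Big)\approx0,\qquad
  \Delta^k\Ric\approx\nabla^2\Delta^{k-1}(\alpha_kS+\beta_kV),
\end{equation}
with constants $\alpha_k$, $\beta_k$. (The first expression is the familiar leading term of the heat invariants \cite{Gil}.)

Take $k=M+2$. Combining the first relation for $k$ with the Laplacian of that for $k-1$, we get $\Delta^{k-1}S\approx0$ and $\Delta^{k-1}V\approx0$. Hence
\[
  \Delta^k\Ric=Q_1,\qquad \Delta^{k+1}V=Q_2,
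\]
where $Q_1$ and $Q_2$ are at least quadratic and have weights $2k+2$ and $2k+4$. Thus $Q_1$ contains at most $2k-2$ derivatives of the curvature and of $V$, and $Q_2$ at most $2k$.

In harmonic coordinates, $\Ric_{ij}=-\frac12g^{ab}\partial_a\partial_bg_{ij}$ plus terms of first order \cite{DK}. We have thus obtained an analytic system of order $2k+2$ for $(g_{ij},V)$. Its principal symbol is triangular, with non-zero multiples of $|\xi|^{2k+2}$ on the diagonal. Smooth solutions of analytic elliptic systems are analytic \cite{Mor}.
\end{proof}

Harmonic charts then form an analytic atlas, and the exponential maps are analytic. In particular, $U_{M+1}(x,y)=0$ whenever $d(x,y)$ is less than the injectivity radius $\inj X$.

Next we extend the kernel formulas of \cite{KST}. Put
\[
  \J_\sigma(\lambda)=\Gamma(1+\sigma)\sum_{i\ge0}\frac{(-\lambda/4)^i}{i!\,\Gamma(1+\sigma+i)}
  =\Gamma(1+\sigma)\Big(\frac2{\sqrt\lambda}\Big)^\sigma J_\sigma(\sqrt\lambda).
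\]
For $0<\sigma<1$, the function $u=t^{2\sigma}\J_\sigma(t^2L)h$ solves \eqref{ext} with $u\to0$ and $\frac1{2\sigma}t^{1-2\sigma}\partial_tu\to h$ as $t\to0$. When $V$ is bounded below, $L$ also denotes the Friedrichs extension.

\begin{prop}\label{kernel}
Let $X$ be complete, let $V$ be bounded below, and suppose that $U_{M+1}=0$. For $\sigma>0$, $h\in C_c^\infty(X)$ and $0<t<\inj X$,
\begin{equation}\label{wavekernel}
  t^{2\sigma}\J_\sigma(t^2L)h(x)=\frac{\Gamma(1+\sigma)}{\pi^{n/2}}\sum_{k=0}^M4^{-k}
  \int_XU_k(x,y)\,\chi^{\sigma-\frac n2+k}\big(t^2-d(x,y)^2\big)\,h(y)\,dy .
\end{equation}
If $\inj X=\infty$, then for every $s>0$ the kernel of $e^{-sL}$ is
\begin{equation}\label{heatkernel}
  p_s(x,y)=(4\pi s)^{-n/2}e^{-d(x,y)^2/4s}P(x,y,s),\qquad P(x,y,s)=\sum_{k=0}^Ms^kU_k(x,y).
\end{equation}
\end{prop}

\begin{proof}
Let $u$ be the right-hand side of \eqref{wavekernel}. With $y=\exp_x(tv)$, the $k$th integral becomes
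\[
  t^{2\sigma+2k}\int\chi^{\sigma-\frac n2+k}(1-|v|^2)\,f_k(x,tv)\,dv
\]
with $f_k$ smooth. So $w=t^{-2\sigma}u$ is smooth and even in $t$. Since $\int\chi^{\sigma-n/2}(1-|v|^2)\,dv=\pi^{n/2}/\Gamma(1+\sigma)$, we have $w(\cdot,0)=h$. By completeness, $w$ has compact support in $x$, locally uniformly in $t$.

For large $\sigma$ we may differentiate under the integral sign, and \eqref{step} shows that $u$ solves \eqref{ext}. By analytic continuation this holds for all $\sigma>0$. In terms of $w$, the equation reads
\[
  w(t)=h-\int_0^t\tau^{-1-2\sigma}\int_0^\tau s^{1+2\sigma}Lw(s)\,ds\,d\tau .
\]
On each bounded spectral subspace of $L$ this Volterra equation has a unique continuous solution, given by the power series $\J_\sigma(t^2L)$. This proves \eqref{wavekernel}.

Now let $\inj X=\infty$ and take $\sigma=n$. Pair \eqref{wavekernel} with a test function, multiply by $e^{-\tau/4s}$, where $\tau=t^2$, and integrate over $\tau>0$. Fubini's theorem applies on the left because $|\J_\sigma(\tau\lambda)|\le e^{C\sqrt\tau}$ on the spectrum of $L$, and on the right because the supports are compact. The formulas
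\[
  \int_0^\infty e^{-\tau/4s}\tau^\sigma\J_\sigma(\tau\lambda)\,d\tau=\Gamma(1+\sigma)(4s)^{\sigma+1}e^{-s\lambda},
  \qquad
  \int_0^\infty e^{-\tau/4s}\chi^a(\tau-r^2)\,d\tau=(4s)^{a+1}e^{-r^2/4s}
\]
then give \eqref{heatkernel}.
\end{proof}

The condition $V\ge0$ corresponds to $\varphi=1$ in the next result. Other choices of $\varphi$ will be needed in Section \ref{secclosed}.

\begin{prop}\label{rigid}
Let $X$ be complete with $\inj X=\infty$, let $V$ be bounded below, and let $L$ have a finite Hadamard expansion. Suppose that $L\varphi\ge0$ for a bounded smooth function $\varphi$ which attains a positive minimum. Then $X$ is isometric to $\R^n$ and $V=0$.
\end{prop}

\begin{proof}
\textbf{Part I}: We bound the heat kernel. All geodesics of $X$ are minimizing. In this situation Croke's theorem \cite[Theorem 11]{Cro} gives
\[
  \vol(\partial D)^n\ge c_n\vol(D)^{n-1}
\]
for every bounded smooth domain $D$, with no assumption on curvature. This implies the $L^1$ Sobolev inequality, and hence the Nash inequality
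\[
  \|f\|_2^{2+4/n}\le C\|\nabla f\|_2^2\,\|f\|_1^{4/n},\qquad f\in C_c^\infty(X).
\]
The operator $\varphi^{-1}L\varphi$ on $L^2(\varphi^2dx)$ has the quadratic form
\begin{equation}\label{form}
  \langle L(\varphi f),\varphi f\rangle=\int|\nabla f|^2\varphi^2\,dx+\int f^2\varphi\,L\varphi\,dx .
\end{equation}
Since $L\varphi\ge0$, this is a Dirichlet form. Since $\varphi$ lies between two positive constants, it satisfies the same Nash inequality. Nash's theorem \cite[Section 2.4]{Dav} now yields
\[
  0\le p_s(x,y)\le Cs^{-n/2},\qquad s>0 .
\]

\textbf{Part II}: We show that the expansion has only one term. By \eqref{heatkernel}, the polynomial $P(x,x,\cdot)$ is bounded on $(0,\infty)$, so it equals its constant term $1$. Since $e^{-sL}$ is a positive operator, $p_s(x,y)^2\le p_s(x,x)p_s(y,y)$, that is,
\[
  0\le P(x,y,s)\le e^{d(x,y)^2/4s}.
\]
Letting $s\to\infty$, we see that $P(x,y,\cdot)$ is constant and at most $1$. Thus $U_0\le1$ and $U_1=0$, and \eqref{transport} gives $LU_0=0$.

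\textbf{Part III}: Let $y$ be a minimum point of $\varphi$, and put $f=U_0(\cdot,y)/\varphi$. Then
\[
  \operatorname{div}(\varphi^2\nabla f)=\varphi\Delta U_0-U_0\Delta\varphi=U_0\,L\varphi\ge0,
  \qquad f\le\frac1{\varphi(y)}=f(y).
\]
By the strong maximum principle, $f$ is constant. Hence $\varphi=\varphi(y)U_0(\cdot,y)\le\varphi(y)$, so $\varphi$ is constant and $U_0(\cdot,y)=1$. It follows that $V=LU_0=0$.

Every point is now a minimum point of $\varphi$, so $\Theta\equiv1$. The quadratic term in the Taylor series of $\Theta$ gives $\Ric=0$. Equality then holds in Bishop's volume comparison, and $X$ is Euclidean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Corollary \ref{loops} in the next section, whose proof uses only Lemma \ref{analytic} from this one, shows that $\inj\widetilde X=\infty$. Apply Proposition \ref{rigid} on $\widetilde X$ with $\varphi=1$.
\end{proof}

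\begin{remark}
Each hypothesis of Theorem \ref{main} is needed, even under Huygens' principle.
\begin{itemize}
\item On the incomplete half-space $x_1>0$ in $\R^5$, Stellmacher's potential $V=2/x_1^2$ has $U_1=-2/(x_1y_1)$ and $U_2=0$.
\item On hyperbolic $3$-space of curvature $-\varepsilon$, the potential $V=-\varepsilon$ has $U_1=0$. So $V\ge0$ cannot be weakened to $V\ge-\varepsilon$.
\item On the unit sphere $S^3$, the potential $V=1$ has $U_1=0$. Taking a product, we get $U_1=0$ on $S^3\times H^3\times\R$ with $V=0$. So asphericity cannot be omitted even for the pure wave equation.
\end{itemize}
\end{remark}

\section{Conjugate points}\label{secconj}

In this section $X$ is complete and $V$ is arbitrary.

\begin{theorem}\label{even}
If $L$ has a finite Hadamard expansion, then every conjugate point of $X$ has even multiplicity.
\end{theorem}

\begin{cor}\label{loops}
Suppose that $L$ has a finite Hadamard expansion, and let $x\in\widetilde X$ be a regular value of $\exp_y$. The $i$th integral homology group of the loop space $\Omega\widetilde X$ is free, and its rank is the number of geodesics of index $i$ from $y$ to $x$. It vanishes for odd $i$, and $\pi_2(X)=0$. If $X$ is aspherical, then $\inj\widetilde X=\infty$.
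\end{cor}

\begin{proof}[Proof of Corollary \ref{loops}]
The space $\Omega\widetilde X$ has the homotopy type of a CW complex with one $i$-cell for each geodesic of index $i$ from $y$ to $x$ \cite[Theorem 17.3]{Mil}. The index is a sum of multiplicities, so all cells have even dimension. This proves the claims about homology, and $\pi_2(X)=\pi_1(\Omega\widetilde X)=0$.

If $\widetilde X$ is contractible, no geodesic from $y$ to a regular value has positive index. A conjugate point would produce an open set of non-conjugate vectors of positive index, and by Sard's theorem some of them would be mapped to regular values. So there are no conjugate points, and each $\exp_y$ is a diffeomorphism onto $\widetilde X$.
\end{proof}

We turn to the proof of Theorem \ref{even}, which requires three lemmas. Assume that the expansion is finite and fix $y$. Write $v=r\theta$ with $|\theta|=1$, and let $\Sigma=\{\Theta=0\}\subset T_yX$ be the conjugate locus. By Lemma \ref{analytic}, $\exp_y$ is analytic. The pull-back of $L$ to $T_yX\setminus\Sigma$, again denoted by $L$, has coefficients that are analytic functions divided by powers of $\Theta$. We use the following standard property of Jacobi fields \cite{War}.

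\smallskip
\noindent(J) \emph{If $r_0\theta_0$ has multiplicity $m$, then $r\mapsto\Theta(r\theta_0)$ has a zero of order $m$ at $r_0$. For $\theta$ near $\theta_0$, the multiplicities of the conjugate vectors $r\theta$ with $r$ near $r_0$ add up to $m$.}

\begin{lemma}\label{top}
There is a complex-valued analytic solution of $LU=0$ on $T_yX\setminus\Sigma$, not identically zero on any open set, with the following property. Suppose that near a point of $\Sigma$, the function $\Theta$ is $\phi^m$ times a non-vanishing analytic function, where $\phi$ is analytic and $\partial_r\phi\ne0$. Then near this point, for $\phi>0$,
\begin{equation}\label{expansion}
  U=\phi^{-\frac m2-l}\sum_{i=0}^lf_i\log^i\phi
\end{equation}
for some integer $l\ge0$ and functions $f_i$ that are analytic across $\phi=0$.
\end{lemma}

\begin{proof}
Given $R$, choose $\delta>0$ so that $\Theta$ and the pulled-back metric and potential extend holomorphically in $r$ to $|\real r|\le R$, $|\imag r|<\delta$, analytically in $\theta$. By (J), Rouch\'e's theorem and compactness, we may assume that all zeros of $r\mapsto\Theta(r\theta)$ in this rectangle are real. Let
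\[
  D=\{(r,\theta):0<\real r<R,\ 0\le\imag r<\delta,\ \Theta(r\theta)\ne0\}.
\]
Continue $\Theta^{1/2}$ from small $r$ to $D$ through the upper half of the rectangle. With $u_k=\Theta^{1/2}U_k$, equation \eqref{transport} becomes
\begin{equation}\label{ode}
  \partial_r(r^ku_k)=-r^{k-1}\,\Theta^{1/2}L\big(\Theta^{-1/2}u_{k-1}\big).
\end{equation}
Integrating in $r$ continues each $U_k$ to a single-valued analytic function on the connected set $D$. Let $M$ be the last index for which $U_M(\cdot,y)$ is not identically zero. Then $U_{M+1}=0$ on $D$, and so $LU_M=0$. Let $U$ be the restriction of $U_M$ to real $r$. It does not depend on $R$ or $\delta$, and by the identity theorem it does not vanish on any open set.

For \eqref{expansion}, use $(\phi,\theta)$ as local coordinates and consider polynomials in $\log\phi$ whose coefficients are analytic functions divided by powers of $\phi$. This class is preserved by $\Theta^{1/2}L\Theta^{-1/2}$. It is also preserved by integration in $r$, as one sees by integrating Laurent series term by term. By \eqref{ode} it contains every $u_k$.
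\end{proof}

By the \emph{leading term} of \eqref{expansion} we mean the term $f\phi^a\log^i\phi$ in which $f$ is a non-zero function of the remaining coordinates, $a$ is minimal, and $i$ is maximal for this $a$. Note that $a\in\frac m2+\Z$.

A \emph{fold} of $\exp_y$ is a point near which it takes the form $(\phi,x'')\mapsto(\phi^2,x'')$ in analytic coordinates.

\begin{lemma}\label{nofold}
The map $\exp_y$ has no folds.
\end{lemma}

\begin{proof}
At a fold, $\Theta$ is $\phi$ times a non-vanishing function, and $\partial_r\phi\ne0$ by (J). So Lemma \ref{top} applies with $m=1$. In the coordinates $(x_1,x'')$ on $X$, where $x_1=\phi^2$, the leading term of $U$ is $f(x'')\,x_1^{b}\log^ix_1$ with $b\in\frac14+\frac12\Z$. The coefficient of $x_1^{b-2}\log^ix_1$ in $LU$ is then
\[
  -b(b-1)\,g^{11}(0,x'')\,f(x''),
\]
which is not identically zero. This contradicts $LU=0$.
\end{proof}

The absence of folds turns out to control all the other singularities.

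\begin{lemma}\label{fibres}
Each connected component $F$ of a fibre of $\exp_y$ is a compact submanifold, with $T_vF=\ker d_v\exp_y$ for all $v\in F$. The length $|v|$ is constant on $F$.
\end{lemma}

\begin{proof}
Let $v_0=r_0\theta_0$ have multiplicity $m\ge1$, and put $\gamma(r)=\exp_y(r\theta_0)$ and $z=\gamma(r_0)$. It suffices to show that $\exp_y^{-1}(z)$ is an $m$-dimensional submanifold near $v_0$. Indeed, its tangent space is then the kernel, which is orthogonal to $v$ by the Gauss lemma. So $|v|$ is constant on $F$, and $F$ is closed and bounded.

\textbf{Part I}: We describe $\exp_y$ by a family of functions. Fix $r_1<r_0$ so close to $r_0$ that $r_1\theta_0\notin\Sigma$ and that $w_0=\gamma(r_1)$ lies in a strongly convex ball about $z$. The points $\exp_y(r_1\theta)$, with $\theta$ near $\theta_0$, form an analytic hypersurface $W$. Put $\Phi(w,x)=d(w,x)$ for $w\in W$ and $x$ near $z$.

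The point $w=\exp_y(r_1\theta)$ is critical for $\Phi(\cdot,x)$ exactly when $x=\exp_y(r\theta)$ for some $r$ near $r_0$. Thus $\{\partial_w\Phi=0\}$ is identified with a neighbourhood of $v_0$, and its projection to the $x$ variable is $\exp_y$. The matrix $\partial_x\partial_w\Phi$ has rank $n-1$, because $w_0$ and $z$ are not conjugate.

Let $H(r)$ be the Hessian of $\Phi(\cdot,\gamma(r))$ at $w_0$. The kernel of $H(r_0)$ has dimension $m$. Moreover, $H'(r)$ is negative definite. Indeed, the second variation formula gives $H'(r)(e,e)=-|Y'(r)|^2$, where $Y$ is the Jacobi field along $\gamma$ with $Y(r_1)=e$ and $Y(r)=0$.

Choose coordinates $w=(\xi,\eta)$ centred at $w_0$, such that the directions $\xi\in\R^m$ span the kernel of $H(r_0)$ and $H'(r_0)=-|\xi|^2$ there. Eliminate $\eta$ by solving $\partial_\eta\Phi=0$, and subtract the value at $\xi=0$. We obtain an analytic function $G(\xi,x)$ with the same critical points as $\Phi$. It satisfies $G(\xi,z)=O(|\xi|^3)$, and $\partial_x\partial_\xi G$ has rank $m$.

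We can therefore choose an analytic map $x(s,b)$, with $s\in\R$ and $b\in\R^m$, such that $x(s,0)=\gamma(r_0+s)$ and $\partial_b\partial_\xi G=-I$ at the origin. Since $\xi=0$ is critical whenever $b=0$,
\begin{equation}\label{unfold}
\begin{split}
  G(\xi,x(s,b))={}&G(\xi,z)-\tfrac s2|\xi|^2-b\cdot\xi\\
  &+O\big(|s||\xi|^2(|s|+|\xi|)+|b||\xi|(|\xi|+|s|+|b|)\big).
\end{split}
\end{equation}
If $G(\cdot,z)$ vanishes identically, the fibre is an $m$-dimensional submanifold near $v_0$, as desired.

\textbf{Part II}: Suppose that it does not. We shall find a fold. Let $p$ be the lowest homogeneous part of $G(\cdot,z)$, of degree $q\ge3$. By \eqref{unfold},
\[
  G_\varepsilon(\xi,s,b)=\varepsilon^{-q}G\big(\varepsilon\xi,x(\varepsilon^{q-2}s,\varepsilon^{q-1}b)\big)
  \longrightarrow G_0(\xi,s,b)=p(\xi)-\tfrac s2|\xi|^2-b\cdot\xi
\]
as $\varepsilon\to0$, locally uniformly with all derivatives.

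Let $\xi_*$ maximize $|p|$ on the unit sphere, and put $c=p(\xi_*)\ne0$. By homogeneity, $\xi_*$ is an eigenvector of $p''(\xi_*)$ with eigenvalue $q(q-1)c$. By maximality, $p''(\xi_*)/c\le q$ on $\xi_*^\perp$, so this eigenvalue is simple. Take $s=q(q-1)c$ and $b=\nabla p(\xi_*)-s\xi_*$. Then $\xi_*$ is a critical point of $G_0(\cdot,s,b)$ whose Hessian has kernel $\R\xi_*$. The third derivative in this direction is $q(q-1)(q-2)c\ne0$.

For $G_0$, the gradient at $\xi_*$ and this simple eigenvalue of the Hessian are local coordinates in the $(s,b)$ space. By the implicit function theorem, for small $\varepsilon$ we can adjust $(s,b)$ so that $\xi_*$ is a critical point of $G_\varepsilon$ of the same kind: its Hessian has a one-dimensional kernel, along which the third derivative is non-zero. Hence $G(\cdot,x)$ has such a critical point near $\xi=0$, for some $x$ near $z$.

At this point, eliminate the $m-1$ non-degenerate variables. What remains is a function $\widetilde G(\xi,x)$ of one variable $\xi$, with $\widetilde G'=\widetilde G''=0$, $\widetilde G'''\ne0$ and $\partial_x\widetilde G'\ne0$. By the Weierstrass preparation theorem, its critical set is
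\[
  (\xi-\alpha(x))^2=\beta(x),\qquad d\beta\ne0 .
\]
Taking $\phi=\xi-\alpha(x)$ and $x_1=\beta(x)$ exhibits a fold of $\exp_y$, contrary to Lemma \ref{nofold}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{even}]
Suppose that $\exp_y$ has conjugate vectors of odd multiplicity, and let $m$ be the smallest odd multiplicity that occurs. Let $F$ be the fibre component through a vector of multiplicity $m$, and let $z=\exp_yF$. By Lemma \ref{fibres}, $F$ is a compact $m$-manifold, all of whose points have multiplicity $m$ and the same length.

\textbf{Part I}: We show that near $F$ the map $\exp_y$ is a polar coordinate map. By (J), each ray passing near a point of $F$ has there a conjugate vector of odd multiplicity at most $m$. By minimality, this multiplicity is $m$, and there is no other conjugate vector nearby on the ray. Applying the implicit function theorem to $\partial_r^{m-1}\Theta$, we see that near $F$ the set $\Sigma$ is an analytic graph $r=r(\theta)$. Moreover, $\Theta$ is $\phi^m$ times a non-vanishing function, where $\phi=r-r(\theta)$.

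By Lemma \ref{fibres}, the fibres through points of $\Sigma$ stay in $\Sigma$. So the restriction of $\exp_y$ to $\Sigma$ has constant rank $n-1-m$ near $F$. Near each point of $F$ it is a submersion onto a germ at $z$ of a submanifold $N$ of codimension $m+1$. Since $r$ is constant along the fibres, $r=\ell\circ\exp_y$ on $\Sigma$ for a germ of a function $\ell$ on $N$. Both germs are locally constant along the connected set $F$, and hence independent of the point of $F$.

Take Fermi coordinates $(x',x'')\in\R^{m+1}\times\R^{n-m-1}$ centred at $z$, with $N=\{x'=0\}$. Then $x'\circ\exp_y=\phi\,\nu$ for an analytic function $\nu$ with values in $\R^{m+1}$. It does not vanish on $\Sigma$, because $d\exp_y$ has rank $n-m$ there. Put $\rho=\phi|\nu|$ and $\omega=\nu/|\nu|\in S^m$, so that
\[
  \exp_y=(\rho\omega,x'').
\]
The Jacobian of $\exp_y$ vanishes to order exactly $m$ on $\Sigma$, and so does that of the polar coordinate map. Therefore $(\rho,\omega,x'')$ are local coordinates near each point of $F$. In particular, $\omega\colon F\to S^m$ is a local diffeomorphism.

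This map is also injective. To see this, consider the unit velocity at $z$ of the geodesic given by $v\in F$. By the Gauss lemma, its component tangent to $N$ is $\nabla\ell(z)$, which does not depend on $v$. Its normal component is $\nu$, a positive multiple of $\omega$. So $\omega$ determines this velocity, and hence $v$. Consequently $(\rho,\omega,x'')$ identifies a neighbourhood of $F$ with a neighbourhood of $\{0\}\times S^m\times\{0\}$.

\textbf{Part II}: Apply Lemma \ref{top} with $\rho$ in place of $\phi$. The coefficients of the expansion are unique, so they are defined on all of $S^m$. Thus $U$ has a leading term
\[
  f(\omega,x'')\,\rho^a\log^i\rho,\qquad a\in\tfrac12+\Z,
\]
where $f$ is smooth on $S^m\times\{|x''|<\varepsilon\}$ and not identically zero. In Fermi coordinates, $L+\Delta_{x'}$ lowers the exponent of $\rho$ by at most one, where $\Delta_{x'}$ is the Euclidean Laplacian on $\R^{m+1}$. The coefficient of $\rho^{a-2}\log^i\rho$ in the equation $LU=0$ therefore gives
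\[
  \Delta_{S^m}f+a(a+m-1)f=0 .
\]
The eigenvalues of $-\Delta_{S^m}$ are $j(j+m-1)$ for $j=0,1,2,\dots$. Hence $a=j$ or $a=1-m-j$ for some $j$. This is impossible, since $a$ is not an integer.
\end{proof}

\begin{remark}
Corollary \ref{loops} gives obstructions that do not depend on the metric or the potential. For example, no $L$ has a finite Hadamard expansion on an even-dimensional sphere, on $\mathbb{CP}^k$, or on $S^2\times S^3$.
\end{remark}

\section{Closed manifolds}\label{secclosed}

We now let $X$ be closed and allow $V$ to have any sign. The following three results will be proved.

\begin{theorem}\label{torus}
Let $X$ be closed and aspherical with amenable fundamental group, for instance a torus. Then $L$ has a finite Hadamard expansion if and only if $X$ is flat and $V=0$.
\end{theorem}

\begin{theorem}\label{sphere}
Let $X$ be closed, and let $\widetilde X$ be homotopy equivalent to $S^n$. Then $\partial_t^2u+Lu=0$ satisfies Huygens' principle if and only if $n$ is odd, $X$ has constant curvature $\kappa>0$, and $V=\kappa(n-1)^2/4$.
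\end{theorem}

\begin{cor}\label{seven}
The equivalence in Theorem \ref{sphere} holds for every closed manifold of dimension $n\le7$ with finite fundamental group.
\end{cor}

The bound on the dimension is optimal, since $U_1=0$ on $S^3\times S^3\times S^3$ with $V=3$.

\begin{proof}[Proof of Theorem \ref{torus}]
Suppose that the expansion is finite. By Corollary \ref{loops}, $\inj\widetilde X=\infty$, so \eqref{heatkernel} holds on $\widetilde X$. For $h\in C_c^\infty(\widetilde X)$, the function $\langle e^{-sL}h,h\rangle$ then grows at most polynomially as $s\to\infty$. By the spectral theorem, $L\ge0$ on $L^2(\widetilde X)$.

Let $\lambda_1$ be the lowest eigenvalue of $L$ on $X$, and lift a positive eigenfunction $\varphi$ to $\widetilde X$. Since $\pi_1(X)$ is amenable, there are $f_i\in C_c^\infty(\widetilde X)$ with $\|\nabla f_i\|_2/\|f_i\|_2\to0$ \cite{Bro}. Inserting them in \eqref{form} gives $\lambda_1\ge0$. Thus $L\varphi=\lambda_1\varphi\ge0$, and Proposition \ref{rigid} applies on $\widetilde X$. The converse is clear.
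\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
The sufficiency is due to Lax and Phillips \cite{LP}. Assume that Huygens' principle holds. Then $n$ is odd, and we may replace $X$ by the closed manifold $\widetilde X$.

\textbf{Part I}: We determine the metric. The homology of $\Omega S^n$ is $\Z$ in the degrees divisible by $n-1$, and zero otherwise. By Corollary \ref{loops}, the geodesics from $y$ to a regular value of $\exp_y$ have the indices $0,n-1,2(n-1),\dots$, each occurring once. Such geodesics are dense, and the index is locally constant off $\Sigma$. So conjugate vectors exist, and each has multiplicity $n-1$.

Let $r_y$ be the least length of a conjugate vector in $T_yX$. By Lemma \ref{fibres}, the fibre through such a vector contains the whole sphere $|v|=r_y$. Thus all geodesics from $y$ meet at a point $y'$ at time $r_y$.

A geodesic from $y$ of length less than $r_y$ has index zero. If it ends at a regular value, it is the only such geodesic and is therefore minimizing. By density, all geodesics from $y$ minimize up to time $r_y$, and they cannot minimize beyond it. Hence the cut locus of $y$ is $\{y'\}$, and $d(y,x)+d(x,y')=r_y$ for all $x$. The triangle inequality then shows that $r_y$ is the diameter of $X$.

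So $X$ is a wiedersehen manifold: the cut locus of every point is a single point, at a distance equal to the diameter. By the theorem of Berger, Kazdan, Weinstein and Yang \cite{Bes,Yan}, such a manifold is a round sphere. We normalize its curvature to be $1$.

\textbf{Part II}: We determine the potential. Apply \eqref{wavekernel} with $\sigma=\frac12$. Only the indices $k\le\frac{n-3}2$ occur, so the kernel of $\sin(t\sqrt L)/\sqrt L$ is supported in $\{d(x,y)=t\}$ for $0<t<\pi$. Letting $t\to\pi$, we see that the kernel of
\[
  T=\frac{\sin(\pi\sqrt L)}{\sqrt L}
\]
is supported on the graph of the antipodal map. Composing $T$ with this map gives a bounded operator on $L^2$ whose kernel is supported on the diagonal, that is, a multiplication operator. It is also compact, so $T=0$. Hence every eigenvalue of $L$ is the square of a positive integer.

The same is true of $L_0=-\Delta+(n-1)^2/4$. Put $Q=V-(n-1)^2/4$. By the minimax principle, corresponding eigenvalues of $L$ and $L_0$ differ by at most $\|Q\|_\infty$. All but finitely many of them therefore coincide, and $\operatorname{Tr}(e^{-sL}-e^{-sL_0})$ extends to an entire function of $s$.

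On the other hand, as in \cite{Gui}, the heat invariants give
\[
  \operatorname{Tr}(e^{-sL}-e^{-sL_0})\sim(4\pi s)^{-n/2}\Big(-s\int Q+s^2\int\big(\tfrac12Q^2+cQ\big)+\dots\Big)
\]
as $s\to0$, for a constant $c$. Since $n$ is odd, no integer powers of $s$ appear, so all the coefficients vanish. Thus $\int Q=\int Q^2=0$, and $Q=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{seven}]
Under Huygens' principle $n$ is $3$, $5$ or $7$, and it suffices to show that the closed manifold $\widetilde X$ is a homotopy sphere. By Corollary \ref{loops} it is $2$-connected. For $n=3$ and $n=5$, Poincar\'e duality then shows that it has the homology of $S^n$.

For $n=7$, the Serre exact sequence of the path fibration gives $H_3(\widetilde X)\cong H_2(\Omega\widetilde X)$, which is free, and $H_4(\widetilde X)\cong H_3(\Omega\widetilde X)=0$. By duality, $H_3(\widetilde X)=0$ as well, and again $\widetilde X$ has the homology of $S^n$. A simply connected homology sphere is a homotopy sphere.
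\end{proof}

\begin{remark}
Amenability cannot be omitted from Theorem \ref{torus}, as closed hyperbolic $3$-manifolds with $V=-1$ show. For a general closed aspherical $X$ with a finite expansion, the proof gives the following: there are no conjugate points, $L\ge0$ on $\widetilde X$, and $L$ has a negative eigenvalue on $X$ unless $X$ is flat and $V=0$. It is natural to expect that every closed manifold on which Huygens' principle holds is locally symmetric. We have proved this only in the cases above.
\end{remark}

\end{document}
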